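\documentclass[11pt]{article}
\usepackage{amsmath, amssymb}

\title{The Mori chambers of a smooth Fano variety do not jump}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\Z{\text{\bf Z}}
\def\Q{\text{\bf Q}}
\def\R{\text{\bf R}}
\def\C{\text{\bf C}}
\def\A{\text{\bf A}}
\def\arrow{\rightarrow}
\def\dash{\dashrightarrow}
\def\qed{\ QED }
\def\tx{\widetilde{X}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\mult}{mult}

\begin{document}
\maketitle

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

The minimal model program for a Fano variety is governed by a finite
amount of combinatorial data. Because the Cox ring is finitely generated
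\cite{BCHM}, the effective cone is divided into finitely many rational
polyhedral cones, the Mori chambers \cite{HK}. Those in the movable cone
are the nef cones of the small $\Q$-factorial modifications, and
adjacent chambers are related by a flip or a divisorial contraction.

Much of this structure is known to survive deformation. Wi\'sniewski
proved that one chamber, the nef cone, is constant in a family of smooth
Fano varieties \cite{W1, W2}. For $\Q$-factorial terminal Fano varieties,
de Fernex and Hacon proved that the Cox ring is flat and that the
effective and movable cones are constant \cite{DH, DH2}; flatness in the
smooth case goes back to Siu \cite{Siu}. They asked whether all the
chambers are constant, and they showed this in dimension at most 3 and
for Gorenstein 4-folds. Totaro then found $\Q$-factorial terminal
counterexamples, in which a flip of the special fiber disappears on
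nearby fibers \cite{Totaro}. His special fibers are singular. For smooth
Fano varieties the question seems to have stayed open. (Choi, Li, and
Zhou study the chambers in families of Fano type after shrinking the
base \cite{CLZ}, which discards the fibers at issue here.)

In this paper, we prove that the whole Mori chamber decomposition is
constant in every family of smooth complex Fano varieties, in any
dimension (Theorem \ref{main}).

One cannot simply apply Wi\'sniewski's theorem to one chamber after
another. The first flip may create singularities, and Totaro's examples
show that the statement then fails in general. We need a way for the
smoothness of $X$ to control a distant singular model. We use arcs,
because the arcs of all the models can be viewed as arcs on the
spectrum of the Cox ring.

To a family of $k$-jets we attach its Duistermaat-Heckman measure on
$N^1(X)$, and we let $k$ go to infinity. Near the point
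$(-K_X+D)\log k$, the measure becomes small when the jets meet the base
locus of $D$ (Theorem \ref{decay}). So these measures see every wall,
even though $-K_X+D$ is ample for $D$ small. On the other hand, that
ampleness makes the measures satisfy finite linear relations, up to
negligible errors (Theorems \ref{count} and \ref{divisor}). The
relations reduce any family of jets to cycles on $X$, whose homology
classes can be moved to a nearby fiber.

Several ideas are borrowed. The appearance of $K_X\log k$, and the
probabilistic way of counting jet differentials, are due to Demailly
\cite{Demailly}. See Cadorel \cite{Cadorel} for an algebraic treatment,
and \cite{DGG} for a recent construction of rational curves by jets.
Our finite-dimensional models of spaces of arcs are adapted from
Drinfeld \cite{Drinfeld}. The shifts of cycles of arcs and the Gamma
functions were suggested by Givental's and Iritani's work on quantum
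cohomology \cite{Givental, Iritani}, although no Gromov-Witten theory is
used. Theorem \ref{decay} relies on Campana and P\u{a}un's
semipositivity theorem \cite{CP}.

\section{Constancy of the Mori chambers}
\label{start}

\begin{theorem}
\label{main}
Let $X\arrow S$ be a smooth projective morphism to a smooth complex
curve whose fibers are Fano varieties. Then the Mori chamber
decomposition of the effective cone of $X_b$ is locally constant in
$b\in S$.
\end{theorem}

Here the spaces $N^1(X_b)=H^2(X_b,\R)$ form a local system. The theorem
implies that the number of small $\Q$-factorial modifications of a
smooth Fano variety is a deformation invariant, as are their nef cones.
It also implies that no flip which occurs in a minimal model program
starting from a smooth Fano variety can deform to an isomorphism.

We set up the notation and prove the easy half here; the proof ends in
section \ref{end}. Fix $0\in S$. Passing to an etale neighborhood, we can
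assume that $S$ is affine with trivial canonical bundle, and that some
lattice $\Lambda$ of line bundles on $X$ contains $A:=-K_X$ and maps
isomorphically to each $\Pic(X_b)$. The ring
$R=\oplus_{L\in\Lambda}H^0(X,L)$ is finitely generated
\cite[Corollary 1.3.2]{BCHM}, and its fiber at $b$ is the Cox ring of
$X_b$ \cite{DH}, \cite[Theorem 6.1]{Totaro}. So all fibers have the same
effective cone $\Eff$.

Choose nonzero homogeneous generators of $R$, of degrees
$D_1,\ldots,D_r$ (some of which are zero). They embed $Y=\Spec R$ in
$V=\A^r$, equivariantly for the torus $T=\Hom(\Lambda,G_m)$. Let
$N=\dim Y$ and $\kappa=r-N$, and let $F$ be a vector of homogeneous
generators for the ideal of $Y$.

A point $y\in V$ is {\it $D$-semistable }if $D$ lies in the cone spanned
by the $D_i$ with $y_i\neq 0$. By Hu-Keel \cite{HK}, two general classes
are in the same chamber of $X_b$ exactly when they have the same
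semistable points in $Y_b$. In the interior of a chamber, the semistable
locus has a geometric quotient, the corresponding model of $X_b$. The
$A$-semistable locus $Y^{\circ}\subset Y$ is a $T$-torsor over $X$.

Shrink $S$ so that the chambers are the same for all $b\neq 0$. The
points of $Y$ which are $D$-semistable but not $D'$-semistable have
closed image in $S$, since the quotient for $D$ is projective over $S$.
Hence each chamber of $X_0$ is contained in a chamber of $X_b$. It
remains to show that a chamber of $X_b$ cannot be subdivided on $X_0$.

\section{Measures attached to families of arcs}

For $f\in V[[z]]$ and $D\in\Eff$, define the {\it level}
$$\ell_D(f)=\min\Big\{\sum t_i\ord f_i:\ t_i\geq 0,\ \sum t_iD_i=D\Big\}
\in[0,\infty].$$
It is zero exactly when $f(0)$ is $D$-semistable. An element $\beta$ of
$\Lambda^{\vee}$ acts by $(z^{\beta}f)_i=z^{\beta\cdot D_i}f_i$, which
adds $\beta\cdot D$ to $\ell_D$. The level of an irreducible family of
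arcs means that of its general member. The letter $C$ denotes various
positive constants, always independent of the integer $k$ below.

Fix a norm with $|A|=1$. If $0<\ell\leq\ell_A(f)$, there is a real
$\beta$ with
\begin{equation}
\label{lp}
\beta\cdot D_i\leq\ord f_i\text{ for all }i,\qquad \beta\cdot A=\ell,
\qquad |\beta|\leq C\ell.
\end{equation}
Indeed, replace $\ord f_i$ by $\min(\ord f_i,C\ell)$, which keeps the
minimum at least $\ell$; take an optimal vertex of the dual linear
program; and scale it down. Suppose that $\ell=\ell_A(f)$ and that
$F(f)$ vanishes to order more than a suitable multiple of $\ell$. Then
$f=z^{\beta}g$ with $g(0)\in Y^{\circ}$, and $\beta$ is integral because
$T$ acts freely on $Y^{\circ}$. Fix an open cone $\mathcal K$ around $A$
on which $\beta\cdot\tau\geq(\beta\cdot A)|\tau|/2$ whenever
$|\beta|\leq C\beta\cdot A$.

Let $P$ be a smooth projective variety of parameters, often a point. A
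{\it cylinder }is an irreducible closed subset $\Sigma$ of
$V[[z]]\times P$, invariant under $T$ and under rescaling of $z$, which
is the inverse image of its truncation $\Sigma_K$ modulo $z^K$ for some
$K$. It lies {\it over $b$ }if the coordinates of degree zero of $f(0)$
are those of $b\in S$. We also allow $P=X$, with the parameter lying over
the same point of $S$ as $f(0)$; over $b$, this amounts to $P=X_b$. The
coefficient of $z^j$ in $f_i$ has weight $(D_i,j)$.

Suppose that $\Sigma$ lies over $b$ and that $P$ is a point. The
Duistermaat-Heckman measure of $\Sigma_K$ on $\Lambda_{\R}$ is
$$\nu_K=\lim_{h\arrow 0}h^{\dim\Sigma_K}\sum_{L,w}
\dim O(\Sigma_K)_{L,w}\,e^{-hw}\,\delta_{hL}.$$
Let $\lambda$ be positive on $\Eff-0$, and put
$\lambda_i=\lambda\cdot D_i$. The Laplace transform
$\widehat{\nu}_K(\lambda)=\int e^{-\lambda\cdot\tau}d\nu_K(\tau)$ is the
equivariant multiplicity of $\Sigma_K$. By degenerating to coordinate
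subspaces, it is a sum of products $\prod 1/(\lambda_i+j)$ with positive
coefficients. For general $P$, the coefficients in this degeneration are
effective cycles on $P$, and we get a measure with values in $H_*(P)$.
To estimate it, it suffices to pair it with the powers of a hyperplane
class.

Now let $k$ be a large integer. Define a measure $\mu_{\Sigma}$,
independent of $K$, by
$$\widehat{\mu}_{\Sigma}(\lambda)=(k-1)!^{-\kappa}\,
\widehat{\nu}_K(\lambda)\prod_{i=1}^r\Gamma(\lambda_i+K)k^{-\lambda_i}.$$
Thus $\mu_{\Sigma}$ is $(K-1)!^r(k-1)!^{-\kappa}$ times the convolution
of $\nu_K$ with a probability measure. When $K-k$ is bounded, each
exponential moment of that probability measure is bounded. The measures
$\mu$ extend additively to cycles and are constant in flat families. For
a nonzero function $G$ on $\Sigma$ of weight $(L,w)$, we have
\begin{equation}
\label{rules}
\mu_{\dv G}=(\partial_L+w)\mu_{\Sigma},\qquad
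\mu_{z^{\beta}\Sigma}=k^{\beta\cdot\sum D_i}e^{-\beta\cdot\tau}
\mu_{\Sigma}.
\end{equation}
We take the second formula as a definition if $z^{\beta}\Sigma$ has
poles.

We next describe the cylinders to be used. Let $J_m$ be the smooth
variety of pairs $(\gamma,\rho)$, where
$\gamma\in Y^{\circ}(\C[z]/z^{2m})$ and $\rho$ is in the image of
$dF_{\gamma}$. The arcs $g\in V[[z]]$ with $g(0)\in Y^{\circ}$ and
$F(g)\equiv 0\pmod{z^{k-m}}$ map onto $J_m$ by
$$g\mapsto(g,\,F(g)/z^{k-m})\pmod{z^{2m}},$$
with affine spaces as fibers. A {\it bounded cycle }$\Sigma$ is a
sequence of cylinders, indexed by $k$, each the closure of the inverse
image of a subvariety $\Sigma_0\subset J_m\times P$. Here $m$ and $P$ are
fixed and $\Sigma_0$ has bounded degree. For $k$ large, the bound on the
degree forces $\Sigma_0$ to be invariant under rescaling $z$ and $\rho$
separately.

We fix a nonprincipal ultrafilter, and all assertions are meant for
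almost all $k$. Then bounded integers are constant, and $\Sigma_0$ is
simply a variety over the ultrapower of $\C$, an algebraically closed
field.

For any cylinder, put $j(\Sigma)=\codim\Sigma-\kappa k$. For a bounded
cycle, let $c(\Sigma)$ be the codimension of the image of $\Sigma_0$
after forgetting $\rho$. For a {\it shifted bounded cycle
}$W=z^{\beta}\Sigma$, put
$$j(W)=j(\Sigma)+\beta\cdot\textstyle\sum D_i,\qquad
u(W)=j(W)-c(\Sigma)-\beta\cdot A.$$

A {\it chart }is a map $\Phi=(x,\phi):V\arrow\A^N\times\A^{\kappa}$ given
by homogeneous polynomials of ample degrees, with $\phi$ vanishing on
$Y$. Write $\Jac=\det d\Phi$. There are finitely many charts such that,
given any two points of $Y^{\circ}$, one of the charts is etale at both.

\begin{lemma}
\label{crude}
Let $\Sigma$ be a cylinder over $b$, and let $\Phi$ be etale at $f(0)$
for general $f\in\Sigma$. Let $1\leq E\leq k/2$, with $j(\Sigma)=O(E)$.
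Suppose that the closure of $\Phi(\Sigma)$ is defined by
$\phi\equiv 0\pmod{z^{k-E}}$, together with a variety of degree $d$ in
the parameters and the other coefficients of index less than $k+E$.
Then, for fixed $\lambda$,
$$\widehat{\mu}_{\Sigma}(\lambda)\leq d\,C^Ek^{j(\Sigma)+C}.$$
\end{lemma}

{\bf Proof. }Let $\Sigma'$ be that closure. The graph of $\Phi$ on
$\Sigma$ is a component of the locus $\Phi(f)=f'$ in the product of
$\Sigma'$ with the space of all arcs over $b$. Cut by the coefficients of
this equation one at a time. Each cut multiplies the equivariant
multiplicity by the weight of the equation, and all components
contribute positively. So $\widehat{\mu}_{\Sigma}(\lambda)$ is at most
$C(k-1)!^{-\kappa}$ times the equivariant class of $\Sigma'$ at
$\lambda$. Degenerating $\Sigma'$ to coordinate subspaces bounds that
class by
$$Cd\,(k+E+C)^{j(\Sigma)+\kappa E}\prod_{i<k-E}(C+i)^{\kappa}.$$
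This gives the result. \qed

\section{Multiplicities at the boundary}

Let $\Sigma$ be a bounded cycle, and write $k'=k-m$ and $n=2m$. In this
section we replace $P$ by an affine open subset. Let $G$ be a polynomial
of bounded degree in the coordinates of $J_m\times P$, nonzero on
$\Sigma$. Choose a chart with $\Jac(f(0))$ nonzero on $\Sigma$. On
$\Sigma$, write $\Phi(f)=(x,z^{k'}\rho)$ and $v=(x,\rho)$. We consider
the components $B$ of $\dv G$ whose general arc is $f=z^{\beta}g$, with
$g(0)\in Y^{\circ}$, $\Jac(g(0))\neq 0$, and $\ord\Jac(f)=e$. Let $B_0$
be the closure of the image of $B$ under $v\bmod z^{n+2e}$ and the
projection to $P$.

\begin{theorem}
\label{count}
The image of $B$ under $v$ and the projection to $P$ is dense in the
full inverse image of $B_0$. For each $\delta>0$, and $e=o(k)$,
$$\sum_B\mult(B)\deg B_0\leq C^{e+1}k^{2\lfloor\delta e\rfloor},$$
where $C$ depends on $\delta$ but not on $e$ or $k$.
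\end{theorem}

In particular, the sum is bounded when $e$ is fixed. B\'ezout's theorem
alone would give $k^{Ce}$, since the equations involve the $k'$th powers
of $e$ unknown roots. The point of the proof is that most of those
powers can be deformed to zero.

{\bf Proof. }We first turn the sum into a number of points. Let
$\mathcal D_i$ be the closure of the set of triples
$(q,\,f\bmod q,\,\Phi(f)\bmod q^2)$. Here $f\in V[z]$ has degree less
than $2i$, and $q$ is a monic factor of $\Jac(f)$ of degree $i$ which is
prime to its cofactor. The pairs $(q,f)$ are etale over $\A^{2ri}$. Two
pairs $(q,f)$ and $(q,f+q\eta)$ give the same triple when
$d\Phi(f)\eta\equiv 0\pmod q$, and this kernel has dimension $i$. So
$\mathcal D_i$ has pure dimension $(2r-1)i$. By the Chinese remainder
theorem, a factorization of $q$ into coprime factors expresses
$\mathcal D_i$ etale locally as a product.

Let $O$ be the completed local ring of a divisor over $B$ in the
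normalization of $\Sigma$, and let $f\in V(O[[z]])$ be the universal
arc. By Weierstrass preparation, $\Jac(f)$ is a unit times a monic
polynomial $q$ which reduces to $z^e$. We have $q(0)\neq 0$. Write
$v=\bar v+z^nq^2v'$ by division, and let $\bar f=f\bmod z^nq$. Let
$\zeta$ be the image of $f$ in $\Sigma_0$. The tuple
$p=(q,\bar f,\bar v,\zeta)$ has transcendence degree at most
$$d:=\dim\Sigma_0+(2r-1)e.$$
Since $G(\zeta)$ has positive valuation, $\dim B_0\leq d-1$. So the
inverse image of $B_0$ has codimension at least
$rn+\dim P-\dim\Sigma_0+e+1$ in the space of $v$ and the parameter. But
this is exactly the codimension of the image of $B$, because $\Phi$ is
etale at $g(0)$ and so raises the codimension of $B$ by
$\beta\cdot\deg\Jac=e$. This proves the first assertion, and shows that
$\dim B_0=d-1$.

Take general linear forms $\xi_1,\ldots,\xi_{d-1}$ in $\bar v$ and the
parameters. Together with the coefficients of $v'$, they lift a
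transcendence basis of the residue field of $O$. The fraction field of
$O$ is a finite extension of $\C(\xi,v')((G))$. The degrees of these
extensions, over all $B$ and all $O$, add up to at least
$\sum\mult(B)\deg B_0$. Let $\Omega$ be a completed algebraic closure of
$\C(\xi,v')((G))$, and consider all embeddings of these fields into
$\Omega$.

Different embeddings give different tuples $p$. Indeed, $p$ and $v'$
determine $\Phi(f)$ and $f\bmod z^nq$. If
$\Phi(f+z^nq\eta)=\Phi(f)$, then multiplying the Taylor expansion by the
adjugate of $d\Phi$ shows that $\eta$ is $z^n$ times terms of order at
least 2 in $\eta$, and so $\eta=0$. Thus we have to count certain tuples
$p$ over $\Omega$, with coordinates of absolute value at most 1, at which
$(\xi,G)$ takes a given generic value.

Next we group the roots of $q$. Let $m_0=\lceil 1/\delta\rceil$ and
$K_0=k/C_1$, for a large integer $C_1$ depending on $m_0$. Since $e<K_0$,
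the set
$$\{z:\ 0<|z|<1,\ |q(z)|\leq|z|^{K_0}\}$$
is a disjoint union of closed discs, each containing a root of $q$. On
the $i$th disc, $|z|$ is a constant $R_i$, the supremum of $|q|$ is
$R_i^{K_0}$, and the radius is at least $R_i^{K_0}$. Call a disc {\it
large }if it contains more than $m_0$ roots, and {\it small }otherwise.
Write $q=q'q''$, where $q'$ has the roots in the large discs.

There are $s\leq\lfloor\delta e\rfloor$ large discs. Choose a root $a_i$
in each one. If $s>0$, assign every root of $q$ to a nearest $a_i$, and
let $n_i$ be the number assigned to $a_i$. By the ultrametric inequality,
the supremum of $|\prod(z-a_i)^{n_i}|$ on a large disc is at most that
of $|q|$. Let
$$\Theta=z^{k'}\bmod\textstyle\prod_i(z-a_i)^{3C_1n_i}.$$
Then $\Theta$ has degree $O(e)$, and $|\Theta/z^{k'}-1|\leq R_i^{2k}$ on
each large disc. There are at most $C^{e+1}$ choices of
$(\deg q',n_1,\ldots,n_s)$, and we fix one.

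We now deform the equations. For a new variable $\epsilon$, define
$\theta$ modulo $q^2$ by
$$\theta\equiv\Theta+\epsilon(z^{k'}-\Theta)\pmod{q'^2},\qquad
\theta\equiv\epsilon z^{k'}\pmod{q''^2}.$$
Let $\mathcal U$ be the closure, in affine space, of the set of tuples
$(\epsilon,q',q'',(a_i),\bar f,\bar v,\zeta)$ with the following
properties. The polynomials $z,q',q''$ are pairwise coprime,
$q'(a_i)=0$, and $\theta$ is invertible. The point $\zeta\in\Sigma_0$
agrees with $(\bar f,\bar v)$ modulo $z^n$. Finally, writing
$\bar v=(x,\rho)$, the triple $(q,\bar f,(x,\theta\rho))$ lies in
$\mathcal D_e$. Every component of $\mathcal U$ has dimension $d+1$ and
dominates the $\epsilon$-line. So the given generic fiber of $(\xi,G)$
is a curve $\Gamma$ over $\Omega$. Our tuples $p$ are among its finitely
many points with $\epsilon=1$.

Number the roots $y_i$ of $q$, by passing to a normal finite cover of
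$\Gamma$. Define the {\it shape }of a point to be the list of numbers
$$|y_i|,\qquad\max(|y_i-y_j|,|y_i|^{K_0}),\qquad
\max(1,\|\bar f\|,\|\bar v\|,\|\zeta\|).$$
Let $p'$ be a point of $\Gamma$ over a complete algebraically closed
extension of $\Omega$, with $|\epsilon|\leq 1$ and with shape close to
that of $p$. We claim that there is a tuple $p''$ of transcendence degree
at most $d$ over $\C$, with the same shape and the same $\zeta$ as $p'$,
such that the two values of $\bar v$ differ by less than 1.

To see this, use slightly larger discs containing the same groups of
roots. The exponents in our estimates change by as little as we like,
and we ignore the change. On the large discs, replace $\rho$ by
$\theta\rho/\Theta$. For the small discs, let $\mathcal C_i$ be the
closure of
$$\{(\epsilon,q,f,x,\rho):\ \epsilon\neq 0,\
(q,f,(x,\epsilon\rho))\in\mathcal D_i\}.$$
Take a small disc with $i\leq m_0$ roots, one of them $a$, and let $q_a$
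be the corresponding factor of $q$. Then
$(\epsilon a^{k'},q_a,\bar f,x,(z/a)^{k'}\rho)$ defines a point of
$\mathcal C_i$. Its coordinates are at most $|a|^{-2m_0}$, and the first
is at most $|a|^{k'}$. The \L ojasiewicz inequality \cite{JKS} bounds a
power of the distance to a fixed variety by the size of its equations
times a power of the size of the point. So there is a point of
$\mathcal C_i\cap\{\epsilon=0\}$ at distance at most $|a|^{k/C_0}$, where
$C_0$ depends only on $m_0$ and the chart. Use it to replace $q_a$,
$\bar f$, $x$, and $(z/a)^{k'}\rho$ on this disc.

Assemble $p''$ from these data by the Chinese remainder theorem, without
changing anything modulo $z^n$. Its transcendence degree is at most $d$,
since a factor of $q$ of degree $i$ contributes at most $(2r-1)i$. The
change in $\bar v$ is $z^nq^2$ times the sum, over the discs, of the
principal parts of the local changes divided by $z^nq^2$. After enlarging
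$C_0$, its coefficients are therefore at most
$\max R_i^{k/C_0-2K_0-n}$. The same holds for $\bar f$. Take
$C_1\geq 4m_0C_0$. Then these changes are less than 1, and the roots move
by less than $R_i^{K_0}$. This proves the claim.

The residues of $\xi_1(p''),\ldots,\xi_{d-1}(p'')$ are algebraically
independent. By Abhyankar's inequality, the value group of $\C(p'')$ has
rational rank 1. So the shape of $p'$ consists of rational powers of
$|G|$. But the shape is a continuous function on the Berkovich curve
\cite{Berkovich}, which is locally connected. It follows that the shape
is constant on the connected component of $p$ in the region
$|\epsilon|\leq 1$. That component is bounded, hence finite over the disc
$|\epsilon|\leq 1$. The number of our tuples is therefore at most the
number of zeros of $\epsilon$ on these components, with multiplicity.

Such a zero is a generic point of a component of
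$\mathcal U\cap\{\epsilon=0\}$. There, $z,q',q''$ are coprime, $\Theta$
is invertible modulo $q'$, and the roots of $q''$ have multiplicity at
most $m_0$. Etale locally, $\mathcal U$ is contained in the fiber product
over the $\epsilon$-line of a constant family with at most $e$ of the
varieties $\mathcal C_i$, $i\leq m_0$. So the multiplicity is at most
$C^e$.

To bound the degrees of these components, write
$q''=\prod_{i\leq m_0}Q_i^i$ with the $Q_i$ squarefree and coprime. The
conditions along $q'$ say that $\Jac(f)\equiv 0\pmod{q'}$ and
$\Phi(f)\equiv(x,\Theta\rho)\pmod{q'^2}$ for some lift $f$ of $\bar f$.
At each root of $Q_i$, certain Taylor coefficients must satisfy the
equations of $\mathcal C_i\cap\{\epsilon=0\}$. These conditions are
congruences modulo $Q_i$ between polynomial expressions in $z$, $\bar f$,
$\bar v$, and boundedly many of their derivatives. Together with the
condition on $\zeta$ and the open conditions above, they define a set of
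dimension at most $d$.

Treating the quotients in all congruences and the coefficients of
$\Theta$ as unknowns, we have $O(e+1)$ equations of bounded degree. The
pair $((a_i),\Theta)$ ranges over a variety of degree at most $k^s$, and
the $s$ equations $q'(a_i)=0$ have degree at most $k$. By B\'ezout's
inequality \cite[Example 8.3.1]{Fulton}, the components have total
degree at most $C^{e+1}k^{2s}$. \qed

\section{Divisors on bounded cycles}

We use two kinds of divisor $Z$ on a bounded cycle $\Sigma$. In the
first, $\Sigma$ lies over a point of $S$, and $Z=\dv G$ for a homogeneous
polynomial $G$ of bounded degree in the coordinates $(\gamma,\rho)$ of
$J_m$. In the second, $Z$ is a fiber of a dominant map from $\Sigma$ to a
smooth curve which factors through $P$, each fiber lying over a point of
$S$. We say that $Z$ has {\it low order }unless its equation involves
$\rho$. Write $Z=Z_{\leq L}+Z_{>L}$, according to the level $\ell_A$ of
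the components.

\begin{theorem}
\label{divisor}
{\rm (1)} For each $L$, $Z_{\leq L}$ is a sum of boundedly many shifted
bounded cycles $B=z^{\beta}\Sigma'$, with $\beta\cdot A=\ell_A(B)$ and
$|\beta|\leq C\beta\cdot A$ as in {\rm (\ref{lp})}.

{\rm (2)} For each $M$ there is an $L$ such that the measure of $Z_{>L}$
gives mass at most $e^{-M|\tau|}$ to the unit ball around any
$\tau\in\mathcal K$ with $|\tau|\geq(\log k)/2$.

{\rm (3)} If $Z$ has low order, then $u(B)\leq u(\Sigma)$ for each
component $B$ of $Z_{\leq L}$.
\end{theorem}

{\bf Proof. }A component of level $\ell=o(k)$ has the form
$z^{\beta}\Sigma'$ by (\ref{lp}). Theorem \ref{count} applies to it in
one of the charts, with $e\leq C\ell$. For $\ell$ bounded, this gives
(1). In general, Lemma \ref{crude} applies to $\Sigma'$ with
$E=O(\ell+1)$. By (\ref{rules}), the components of level $\ell$ give the
ball in (2) a total mass at most
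$$C^{\ell}k^{C'\delta\ell+C}e^{\lambda\cdot\tau-\ell|\tau|/2},$$
where $C'$ is independent of $\delta$. Take $\delta$ small. The sum over
$L<\ell<\ell_0:=k^{1-\eta}$ then satisfies the bound in (2), for any
fixed $\eta>0$ and $L$ large.

Let $B$ have level at least $\ell_0$, possibly infinite. Choose $\beta$
as in (\ref{lp}) with $\beta\cdot A=\ell_0$. Take $K=k+m$. Only the
coordinates with $j\geq\beta\cdot D_i$ occur in the products
$\prod 1/(\lambda_i+j)$ for $B$. Comparing these products term by term
gives
$$\widehat{\mu}_B(\lambda-\beta/2)\leq k^{C'\eta\ell_0}\,
\widehat{\mu}_B(\lambda),$$
with $C'$ independent of $\eta$. Also $\widehat{\mu}_Z(\lambda)\leq k^C$,
by Lemma \ref{crude} applied to $\Sigma$ or to a general fiber. So these
components give the ball a mass at most
$C^{\ell_0}k^{C'\eta\ell_0+C}e^{\lambda\cdot\tau-\ell_0|\tau|/4}$. For
$\eta$ small, this completes the proof of (2).

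Part (3) says that
\begin{equation}
\label{wedge}
c(\Sigma')+\beta\cdot A\geq c(\Sigma)+1.
\end{equation}
This is clear if $\beta=0$, so assume that $\beta\neq 0$. Choose
$s\in R$ of degree a multiple of $A$, nonzero at the origin of the
general arc of both $\Sigma$ and $\Sigma'$. Let $O_k$ be the completed
local ring of a divisor over $B$ in the normalization of $\Sigma$. By
Theorem \ref{count}, $s(f(0))$ has bounded valuation in $O_k$. Divide the
ultraproduct of the $O_k$ by the intersection of the powers of its
maximal ideal. We get a complete discrete valuation ring $O$ and an arc
$f\in Y(O[[z]])$, which now satisfies the equations of $Y$ exactly. We
have $s(f(0))\neq 0$, and $f$ satisfies the conditions on jets imposed by
$\Sigma$. Its reduction is $z^{\beta}g$, where $g$ is generic subject to
the conditions on jets imposed by $\Sigma'$.

Choose a chart which is etale at $g(0)$, and put
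$E=\sum_{i=1}^N\deg x_i$. The canonical bundle of $Y^{\circ}$ has a
generator $\omega$ of degree $A$. So
$dx_1\wedge\cdots\wedge dx_N=\Delta\,\omega$ with $\Delta\in R$ of degree
$E-A$. Let $q$ be the Weierstrass polynomial of $(s\Delta)(f)$, and let
$Q=(zq)^a$ with $a$ large. Let $t$ be the transcendence degree, over the
ultrapower of $\C$, of the field generated by $q$, $x(f)\bmod Q$, and the
parameter. The valuation is nontrivial on this field, because $q$ has a
nonzero root. Looking at the residue field gives
$$t-1\geq N\deg Q+\dim P-c(\Sigma')-\beta\cdot E.$$

For an upper bound, expand $f=(z-y)^{\beta_y}g_y$ at each root $y$ of
$Q$, with $g_y$ an arc in $Y^{\circ}$. Let $d_y$ be the order of
$\Delta(f)$ at $y$, so that $\sum d_y=\beta\cdot(E-A)$. A generically
etale map of smooth varieties raises the codimension of a set of arcs by
the order of its Jacobian \cite[Lemma 3.4]{DL}. So if $g_y$ lies in a set
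of codimension $c_y$, then the germ of $x(f)$ at $y$ lies in a set of
codimension at least $c_y+d_y+\beta_y\cdot A$.

At $y=0$ we have $\beta_y=0$ and $c_y=c(\Sigma)$, counting the parameter.
The position of any other root adds at most 1 to $t$. That is
compensated: either $\beta_y\cdot A\geq 1$, or $\beta_y=0$ and $g_y$
meets the divisor $s\Delta=0$. Therefore
$$t\leq N\deg Q+\dim P-c(\Sigma)-\beta\cdot(E-A),$$
and (\ref{wedge}) follows. \qed

\section{Jet differentials and base loci}

A sequence of distributions $\mu$ on $\Lambda_{\R}$ has {\it exponent at
most $a$ at $D$ }if, for each $\epsilon>0$, there is a neighborhood $U$
of $D$ such that every test function $\psi$ satisfies
$|\psi*\mu|\leq k^{a+\epsilon}$ on $(A+U)\log k$ for almost all $k$.

\begin{theorem}
\label{decay}
Let $W$ be a shifted bounded cycle over a point $b\in S$, and let $D$ be
in the interior of $\Eff$. Then $\mu_W$ has exponent at most
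$u(W)-\ell_D(W)$ at $D$.
\end{theorem}

The idea is that a typical jet differential counted near $(A+D)\log k$
vanishes like a section of a multiple of $D$. We need the atypical ones
to be rarer than any power of $k$, and that is where the theorem of
Campana and P\u{a}un comes in.

{\bf Proof. }By (\ref{rules}), we can assume that $W$ is an unshifted
cycle $\Sigma$. Up to a constant, $-u(\Sigma)$ is the dimension of the
general fiber of the map on $\Sigma_0$ which forgets $\rho$. So cutting
by general hyperplanes of $P$ and pushing forward does not increase $u$,
and we can assume that $P$ is a point.

Next, drop the conditions on $\rho$. We recover $\Sigma$ from the larger
cycle by repeatedly taking a component of the divisor of a function of
weight $(L,O(k))$. Each step raises $u$ by 1, and raises the exponent by
at most 1. So we can assume that $\Sigma$ is defined by the jets modulo
$z^{k-m}$ of a family $\mathcal S$ of arcs in $Y^{\circ}$, of codimension
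$c=c(\Sigma)$. Then $u(\Sigma)=-\kappa m$. Rename $k-m$ as $k$. The
convolution in the definition of $\mu_{\Sigma}$ is harmless by Lemma
\ref{crude}, and it suffices to show that
\begin{equation}
\label{goal}
(k-1)!^N\,\nu_k\big((A+U)\log k\big)\leq k^{-\ell_D(\Sigma)+C\epsilon}
\end{equation}
for a small neighborhood $U$ of $D$.

Let $X\dash X'$ be the model over $S$ given by a chamber containing $D$.
It is $\Q$-factorial and klt. Choose a resolution $\pi:\tx\arrow X$
mapping to $X'$, such that the divisors $E_1,\ldots,E_l$ exceptional over
$X'$ and the fiber over $b$ together have simple normal crossings. Write
$$\pi^*D+K_{\tx/X}\equiv\sum n_aE_a\quad\text{over }X'.$$
Lift $\mathcal S$ to a family $\widetilde{\mathcal S}$ of arcs in
$\widetilde Y=Y^{\circ}\times_X\tx$. Let its general member have order
$o_a$ along $E_a$ and order $e$ along $K_{\tx/X}$. Since $\ell_D$ is the
order along the fixed part of $\pi^*D$, we have
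$\sum o_an_a=\ell_D(\Sigma)+e$. The jets of $\widetilde{\mathcal S}$ have
codimension $c-e$, and they map to those of $\mathcal S$ with fibers of
dimension $e$ \cite[Lemma 3.4]{DL}.

Let $\mathcal J$ be the sheaf on $\tx$ of $T$-invariant functions on the
jets modulo $z^k$ of $\widetilde Y$. It is graded by the weight $w$. It
has a filtration with quotients
$\bigotimes_{0<j<k}\Sym^{m_j}\mathcal E$, where
$\mathcal E=\Omega_{\widetilde Y}/T$ has rank $N$ and determinant
$K_{\tx}$. For a graded vector space $Q$, put
$$\|Q\|=(k-1)!^Nh^{\dim X+N(k-1)}\sum_w\dim Q_w\,e^{-hw}.$$
We let $h$ go to zero with $k$ fixed, and we put $M=(\log k)/h$.

Sums over monomials in the jet variables are then expectations. The
exponents $m_{ij}$, for $1\leq i\leq N$ and $0<j<k$, are independent, and
$hm_{ij}$ is exponentially distributed with mean $1/j$. Suppose that
each monomial in some set contributes at most
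$C(M+\sum m_{ij})^{\dim X}$ to the dimension of $Q$, and that the others
contribute nothing. If the set has probability at most $k^{-a}$, then
$\|Q\|\leq k^{-a+o(1)}$ by H\"older's inequality.

Let $\mathcal I\subset\mathcal J$ be the ideal of jets which have at
least the same order as $\widetilde{\mathcal S}$ along each $E_a$ and
each component of the fiber over $b$. Let $H$ be ample on $\tx$, and let
$\theta=\lceil C/h\rceil$. For $L\in(A+U)M$, put $L'=\pi^*L+\theta H$.
Let $Q_L$ be the image of $H^0(\tx,\mathcal J\otimes L')$ modulo
$\mathcal I^{\theta}$. We claim that
$$h^{-c}k^{-e}\|O(\Sigma_k)_L\|\leq C\|Q_L\|.$$
Choose $c-e$ homogeneous local equations of bounded weight for the jets
of $\widetilde{\mathcal S}$. Also choose $e$ jet coordinates which are
algebraically independent on those jets over the function field of
$\Sigma_k$. The equations have bounded poles along $H$. The coordinates
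have weight less than $k$ and poles of order $O(k)$. Multiply lifts of a
basis of $O(\Sigma_k)_L$ by the monomials of degree at most $1/h$ in the
equations and at most $1/(kh)$ in the coordinates. The products are
linearly independent in $Q_L$, and the weights have grown by $O(1/h)$.
This proves the claim. Summing over $L$, we see that (\ref{goal})
follows from
\begin{equation}
\label{goal2}
\|Q_L\|\leq k^{-\sum o_an_a+C\epsilon}.
\end{equation}

Run a minimal model program with scaling for $(\tx,\sum E_a)$ over $X'$
\cite{BCHM}. Since $X'$ is klt, it contracts all the $E_a$. Number them in
the order of their contraction. Choose
$\epsilon\geq\epsilon_1\gg\cdots\gg\epsilon_l>0$, and put
$t_a=\lceil(n_a+1-\epsilon_a)M\rceil$. Let $y$ be a local equation of
$E_a$, with jet coefficients $y_0,y_1,\ldots$. For a section of
$\mathcal J\otimes L'$, let $\ord_a$ be the lowest total degree in these
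variables of any of its monomials. Equivalently, $\ord_a$ is its order
along $E_a$ as a logarithmic jet differential for $\sum E_a$. Call a
section {\it good }if $\ord_a\geq t_a$ for all $a$.

We first count the good sections modulo $\mathcal I^{\theta}$. Filter by
the monomials in the jet variables. The quotients are vector bundles on a
projective stratum of the normal crossing divisor, and each monomial in
the variables of positive weight contributes at most
$C(M+\sum m_{ij})^{\dim X}$. When $o_a>0$, the monomials which occur have
degree at least $t_a-\theta$ in the $y_j$ with $j\geq o_a$. For
$0<s<o_a$, the relevant exponential moment is
$\prod_{o_a\leq j<k}(1-s/j)^{-1}=O(k^s)$. So these monomials have
probability at most $k^{-\sum o_an_a+C\epsilon}$, as required in
(\ref{goal2}).

The remaining part of $Q_L$ is filtered according to the last index $a$
for which $\ord_a<t_a$, and the value $o$ of that order. We show that its
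norm is smaller than any power of $k$. Let $X_a$ be the model on which
$E_a$ is about to be contracted, with boundary $E=\sum_{i\geq a}E_i$. The
pair $(X_a,E)$ is $\Q$-factorial and dlt. At its points of codimension 2
on $E_a$, it has normal crossings or is a cyclic quotient of a smooth
pair \cite[Theorem 4.15]{KM}. So near these points it underlies a smooth
orbifold with normal crossing boundary. Our logarithmic jet differentials
are defined in codimension 1, and so they extend over this orbifold.

Take their leading coefficients along $E_a$. Pull them back to a normal
finite cover $E'$ of $E_a$ which maps to the orbifold outside a set of
codimension 2. If $E_a$ dominates $S$, pass to its geometric generic
fiber. In that case dimensions have to be multiplied by $\theta$, because
the $\theta$th power of the ideal of $b$ kills $Q_L$. It remains to count
the sections, outside codimension 2 on $E'$, of the bundles
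$$\Big(\bigotimes_j\Sym^{m_j}\mathcal E'\Big)\otimes
L'\Big(-oE_a-\sum_{i>a}t_iE_i\Big).$$
Here $\mathcal E'$ is the logarithmic version of $\mathcal E$ on the
orbifold, with determinant $K_{X_a}+E$.

Let $\Gamma$ be a general complete intersection curve of high degree in
a general fiber of the contraction on $E'$. Then
$\mathcal E'|_{\Gamma}$ has no subbundle of positive degree. Indeed, let
$Z$ be a general fiber of the contraction on $E_a$, with the boundary
$\Delta$ given by adjunction. The restriction of $\mathcal E'$ is built
by extensions from trivial bundles and the orbifold cotangent bundle
$\Omega(Z,\Delta)$. Since $-(K_Z+\Delta)$ is ample, there is a log
canonical boundary $\Delta'\geq\Delta$ with $K_Z+\Delta'\sim_{\Q}0$. For
a log smooth pair with pseudoeffective log canonical class, Campana and
P\u{a}un proved that every quotient of the orbifold cotangent bundle has
nonnegative degree on every movable curve class \cite[Theorem 1.3]{CP}.
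Apply this on a log resolution of $(Z,\Delta')$, giving the exceptional
divisors coefficient 1. It shows that $\Omega(Z,\Delta')$ is semistable
of slope 0. It contains $\Omega(Z,\Delta)$, and our assertion follows from
the Mehta-Ramanathan theorem.

Filter sections by their orders of vanishing along the successive
divisors which cut out $\Gamma$. Each order is $O(M+\sum m_j)$, and the
resulting twists have degree at most 0 on $\Gamma$. Filter
$\mathcal E'|_{\Gamma}$ by line bundles. Use that filtration on the
factors $\Sym^{m_j}\mathcal E'$ with $j>J$, for a large constant $J$, and
put $M_i=\sum_{j>J}m_{ij}$. Each quotient is
$\bigotimes_{j\leq J}\Sym^{m_j}\mathcal E'|_{\Gamma}$ tensored with a
line bundle. If $|M_i-M|\leq\epsilon'M$ for all $i$, the degree of that
line bundle is at most
$$M\Big(\epsilon_aE_a\cdot\Gamma+\sum_{i>a}\epsilon_iE_i\cdot\Gamma
+O(\epsilon'+\text{diam}\,U+1/\log k)\Big).$$
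This is negative when $\epsilon'$ and $U$ are small, because
$E_a\cdot\Gamma<0$. Such a quotient has no sections.

The other monomials have probability $O(k^{-\epsilon'J/2})$, by the
exponential moments of order $\pm J/2$ of $hM_i$. After summing over $o$,
each of them contributes at most $C(M+\sum m_{ij})^{\dim X}$. Since $J$
is arbitrary, (\ref{goal2}) is proved. \qed

\section{Moving a wall to the nearby fibers}
\label{end}

We return to Theorem \ref{main}. Suppose that a chamber $\sigma$ of
$X_b$, for $b\neq 0$ near 0, is subdivided on $X_0$. Choose a general
rational class $D$ in the interior of $\sigma$. A suitable line in the
direction $D$ crosses a wall of $X_0$ inside $\sigma$. So there are
classes $D^-$ and $D^+$ on that line, interior to chambers of $X_0$ in
$\sigma$, and a point $y\in Y_0$ which is $D^-$-semistable but not
$D^+$-semistable. Let $I$ be a closed segment of the line, in the
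interior of $\sigma$, with $D^+$ as one end and $D^-$ in its interior.
After scaling $I$ toward 0, the set $A+I$ lies in $\mathcal K$ and has
norm greater than $1/2$.

Call a sequence of distributions {\it $M$-small }if it has exponent at
most $-M$ at every point of $I$. Call $\mu$ {\it tame }if, for every $M$,
there is a nonzero polynomial $p$ with real roots, independent of $k$,
such that $p(\partial_D)\mu$ is $M$-small. Tameness is preserved by sums,
by derivatives, and by multiplication by powers of $k$ or by
$e^{-\beta\cdot\tau}$.

\begin{lemma}
\label{nearby}
For every shifted bounded cycle $W$ over $b$, $\mu_W$ is tame.
\end{lemma}

{\bf Proof. }Choose $n$ so divisible that
$n\ell_D(f)=\min\ord s_i(f)$, for finitely many monomials
$s_1,\ldots,s_a$ of degree $nD$. Cut $W$ by the leading coefficient of
an $s_i$ which achieves the minimum. By (\ref{rules}) and Theorem
\ref{divisor},
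$$n\big(\partial_D+\ell_D(W)\big)\mu_W=\sum\mu_B+(M\text{-small}),$$
for boundedly many shifted bounded cycles $B\subset W$ with
$u(B)\leq u(W)$. Repeat this with each $B$. Every $a$ rounds raise
$\ell_D$ by at least $1/n$.

Over $b$, the level is a linear function on the interior of $\sigma$.
For, by properness of the quotient, an arc in $Y^{\circ}$ of finite level
can be written as $z^{\beta}g$ with $\beta$ rational and $g(0)$
$D$-semistable. Then $g(0)$ is semistable for all classes in the interior
of $\sigma$. Thus $D'\mapsto\ell_{D'}(B)-\ell_{D'}(W)$ is linear and
nonnegative there, and so it tends to infinity uniformly on $I$ as the
rounds go on. By Theorem \ref{decay}, all the remaining terms are
$M$-small after finitely many rounds. Let $p(\partial_D)$ be the product
of all the operators used. \qed

\begin{lemma}
\label{special}
For every shifted bounded cycle $W$ over $0$ with $P$ a point, $\mu_W$ is
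tame.
\end{lemma}

This is the step that requires $X_0$ to be smooth, rather than just the
total space $X$.

{\bf Proof. }It suffices to treat an unshifted cycle $\Sigma$. For a
cycle $\alpha$ on $X_0$, let $\Sigma(\alpha)$ be the sum of bounded
cycles defined by its inverse image in $J_m$. Over 0, $J_m$ is an
iterated affine bundle over a $T$-torsor on $X_0$. So its Chow group,
equivariant for $T$ and the rescalings of $z$ and $\rho$, is generated by
these inverse images over the polynomial ring of characters.

By Brion \cite[Theorem 2.1]{Brion}, that Chow group is generated by the
invariant subvarieties $W'$, with relations $[\dv G]=\chi[W']$ for
rational functions $G$ of weight $\chi$. Apply this over the ultrapower
of $\C$, and write each $G$ as a quotient of homogeneous polynomials.
Theorem \ref{divisor} expresses $\mu_{\Sigma}$ as a combination of
measures $\mu_{\Sigma(\alpha)}$, an $M$-small term, and terms
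\begin{equation}
\label{terms}
p(\partial,k)\,\mu_{z^{\beta}\Sigma'},\qquad\beta\cdot A\geq 1,\qquad
\deg p+j(z^{\beta}\Sigma')\leq j(\Sigma).
\end{equation}
The coefficient of $\mu_{\Sigma(\alpha)}$ is a polynomial in $\partial$
and $k$ of degree at most $j(\Sigma)-j(\Sigma(\alpha))$.

Since $X_0$ is smooth, its rational Chow ring is generated by Chern
classes of globally generated bundles. So we can take each $\alpha$ to be
the inverse image of a general translate of a subvariety in a product of
Grassmannians.

Let $\mathcal P$ be the bounded cycle with $P=X$ defined by the graph of
$J_m\arrow X$. It is flat over $S$. So its fibers $\mathcal P_0$ and
$\mathcal P_b$ have the same measure, under the identification
$H_*(X_0)=H_*(X_b)$. This measure is tame, by Theorem \ref{divisor} and
Lemma \ref{nearby}. Pair it with the cohomology class of $\alpha$, which
need not stay algebraic on $X_b$. On $\mathcal P_0$, the pairing is
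computed by intersecting each component with $\alpha$ and pushing
forward, by Kleiman's transversality theorem \cite{Kleiman}. The
component of level 0 gives $\Sigma(\alpha)$. The others give shifted
bounded cycles of positive level with the same value of $j$, and an
$M$-small term.

Thus $\mu_{\Sigma}$ is the sum of a tame sequence, an $M$-small sequence,
and terms of the form (\ref{terms}). Apply this to each $\Sigma'$, and
iterate $n$ times, choosing the errors small enough at each stage. The
terms that remain have the form (\ref{terms}) with $\beta\cdot A\geq n$
and $|\beta|\leq C\beta\cdot A$. By Theorem \ref{decay}, their exponent
at $D'\in I$ is at most
$$j(\Sigma)-\beta\cdot(A+D')\leq j(\Sigma)-n/2.$$
So they are $M$-small for $n$ large. \qed

\medskip

{\bf Proof of Theorem \ref{main}. }We construct a cycle over 0 whose
measure is not tame. For $x\in X_0$, let $\Sigma_x$ be the closure of the
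set of arcs $g$ with $F(g)\equiv 0\pmod{z^k}$ and $g(0)\in Y^{\circ}$
over $x$. It is a bounded cycle with $u=0$. Fix a test function
$\psi\geq 0$ of integral 1, and put $\tau_0=(A+D^-)\log k$. We claim that,
for general $x$,
\begin{equation}
\label{lower}
(\psi*\mu_{\Sigma_x})(\tau_0)=1+o(1).
\end{equation}

In each degree $L$, the coordinate ring of the jets in $\Sigma_x$ is
contained in a polynomial ring with $N$ variables of each weight
$1,\ldots,k-1$. The two agree in weight $w$ once $L$ is sufficiently
ample, by a bound which is linear in $w$. So, for fixed $k$,
$\psi*\mu_{\Sigma_x}$ tends to 1 along the ray $\tau_0+sA$.

The derivative along that ray is a constant times $\psi*\mu_Z$. Here $Z$
is cut out by the value at $g(0)$ of a section of a multiple of $A$ which
is nonzero at $x$. On each component $B$ of $Z$, the point $g(0)$ is in
the boundary of a general $T$-orbit in $Y_0$. Such a point is semistable
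only for classes on the boundary of $\Eff$. So $\ell_{D'}(B)>0$ for every
interior class $D'$. For the components of $Z_{\leq L}$, we also have
$u(B)\leq 0$. Theorem \ref{decay} therefore bounds their contribution by
a negative power of $k$ on any interval $0\leq s\leq C\log k$. Beyond
that, it is at most $k^Ce^{-|\tau|/4}$, by Lemma \ref{crude} with
$\lambda$ small. The contribution of $Z_{>L}$ is handled by Theorem
\ref{divisor}(2). Integrating along the ray proves (\ref{lower}).

Since $Y_0$ is irreducible, it contains an irreducible curve through $y$
and a general point. Let $P$ be the smooth projective model of that
curve, with its map to $X_0$. The cycles $\Sigma_x$ for $x$ in $P$ form a
bounded cycle with parameters in $P$. Its fiber at a point over $y$ has
the same measure as a general fiber. By (\ref{lower}) and Theorem
\ref{divisor}, some component $B$ of this special fiber is a shifted
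bounded cycle with $u(B)\leq 0$ and $(\psi*\mu_B)(\tau_0)\geq 1/C$.

Theorem \ref{decay} forces $\ell_{D^-}(B)=0$. So the origin $f(0)$ of a
general arc in $B$ is $D^-$-semistable. By continuity, it has the same
image as $y$ in the geometric quotient for $D^-$, and so it lies in the
orbit of $y$. Hence $\ell_{D^+}(B)>0$. By Theorem \ref{decay} again,
$\mu_B$ has negative exponent at $D^+$, and exponent at most 0 on all of
$I$.

Consider $g(s)=(\psi*\mu_B)(\tau_0+sD)$ on the interval corresponding to
$(A+I)\log k$. By Lemma \ref{special}, $p(d/ds)g=O(1/k)$ for a fixed
polynomial $p$ with real roots. Invert each linear factor of $p$ by
integrating in the direction in which its kernel is bounded. This gives
$$g(s)=\sum_a e^{as}P_a(s)+O(k^{-1/2}),$$
where $a$ runs over the roots of $p$, and the $P_a$ are polynomials of
bounded degree which depend on $k$. The function
$\Psi(s)=\max_a(as+\log\|P_a\|)$ is convex. Up to $O(\log\log k)$, it is
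the logarithm of the maximum of $|\sum e^{as}P_a(s)|$ on a unit interval
around $s$.

Thus $\Psi$ is at most $o(\log k)$ at one end of our interval, and at
most $-(\log k)/C$ at the end given by $D^+$. But it is at least
$-O(\log\log k)$ at the interior point given by $D^-$. This contradicts
convexity. So no chamber of $X_b$ is subdivided on $X_0$. Together with
section \ref{start}, this shows that $X_0$ and $X_b$ have the same
chambers. \qed

\end{document}
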